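\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\les}{\lesssim}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{The Energy-Critical Schr\"odinger Equation near a Moving Soliton}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
This paper describes all finite energy solutions of the focusing energy-critical Schr\"odinger equation in $\R^d$, $d\ge7$, that remain close to the ground state solitons, at rest or in motion. No symmetry, weight or finite mass is assumed. Such a solution is global, its scale and velocity converge, and it is asymptotic to one soliton plus a free wave. In particular, there is no type II blow-up near the ground state.

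We show that these solutions occur after adjusting one parameter of the data. As an application, we prove soliton resolution, without symmetry, just above the ground state threshold.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Overview}
Consider the focusing energy-critical equation
\begin{equation}\label{nls}
i\partial_tu+\Delta u+f(u)=0,\qquad f(u)=|u|^{p-1}u,\quad p=\frac{d+2}{d-2},
\end{equation}
with $u(0)\in\dot H^1(\R^d)$ and $d\ge7$. It conserves the energy
$$E(u)=\frac12\int|\nabla u|^2-\frac1{p+1}\int|u|^{p+1}.$$
The ground state and its rescalings are
$$
W(x)=\Big(1+\frac{|x|^2}{d(d-2)}\Big)^{-\frac{d-2}2},\qquad W_\lambda(x)=\lambda^{-\frac{d-2}2}W(x/\lambda).
$$
For $\pi=(\theta,y,v,\lambda)\in\R\times\R^d\times\R^d\times(0,\infty)$ put
\begin{equation}\label{S}
S_\pi g(x)=e^{i\theta}e^{iv\cdot(x-y)}g(x-y),\qquad Q_\pi=S_\pi W_\lambda.
\end{equation}
If $v$ and $\lambda$ are constant, $\dot y=2v$ and $\dot\theta=|v|^2$, then $Q_{\pi(t)}$ solves \eqref{nls}. We collect the solitons of bounded speed in the scale invariant set
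$$
\cM_\sigma=\{Q_\pi:\ \lambda|v|\le\sigma\},\qquad\sigma\ge0.
$$

We ask what happens to a solution that stays close to $\cM_\sigma$. Closeness does not restrict the scale. The soliton could a priori collapse in finite time (type II blow-up), or shrink or spread as $t\to\infty$, and all of this does occur in dimension three. We show that none of it occurs when $d\ge7$.

Without symmetry, the radiation pushes the soliton around. For data in $\dot H^1$ we only know that the velocity has bounded variation and that $\dot y-2v\in L^2_t$, so the center need not stay near any straight line. The linearized equation therefore contains a large potential that moves along an irregular path. We handle it by the idea of Beceanu and Soffer \cite{BS}. The free propagator is conjugated by the time-dependent symmetries, and the localized Duhamel operator that results depends continuously, \emph{in operator norm}, on the path, in a topology that requires no integrability in time. Its invertibility then needs to be checked only for a soliton at rest.

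Two further difficulties come from the slow decay of $W$.

First, the neutral modes lie at the threshold of the continuous spectrum. For $d=7,8$ they decay too slowly for the spectral projection onto them to be a short range perturbation. We use an exact symplectic condition to fix the velocity, and compactly supported conditions to fix the other parameters.

Second, the dispersive estimates give only $\dot\lambda\in L^2_t$, which does not bound $\lambda$. The natural remedy is to correct $\log\lambda$ by the pairing of the radiation with the soliton. Differentiating this pairing produces the acceleration $\dot v$ times the pairing with $xW$, and $xW\notin\dot H^{-1}$ for $d=7,8$. We replace the soliton in the pairing by a test function adapted to the path, which at distance $r$ from the center sees only the velocity averaged over a time $r^2$. The resulting error is controlled by the total variation of $v$ (Lemma \ref{cutoff}).

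\subsection{Main result}
Distances are measured in $\dot H^1$, and $[0,T_+)$ denotes the maximal forward interval of existence.

\begin{theorem}[Asymptotic stability of trapped solutions]\label{main}
Let $d\ge7$ and $\sigma\ge0$. There exists $\delta_0>0$ with the following property. Suppose that $0<\delta\le\delta_0$ and that $u$ solves \eqref{nls} with
$$
\dist(u(t),\cM_\sigma)<\delta\qquad\text{for all }t\in[0,T_+).
$$
Then $T_+=\infty$, and there exist $\lambda_\infty>0$, $v_\infty\in\R^d$, $u_+\in\dot H^1$ and $C^1$ functions $\theta(t)$, $y(t)$ such that, as $t\to\infty$,
\begin{equation}\label{res}
\begin{gathered}
\big\|u(t)-Q_{(\theta(t),y(t),v_\infty,\lambda_\infty)}-e^{it\Delta}u_+\big\|_{\dot H^1}\to0,\\
\dot y(t)\to2v_\infty,\qquad\dot\theta(t)\to|v_\infty|^2.
\end{gathered}
\end{equation}
Moreover, if an element of $\cM_\sigma$ with scale $\lambda_0$ and velocity $v_0$ lies within $\delta$ of $u(0)$, then
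$$
\|u_+\|_{\dot H^1}+|\lambda_\infty/\lambda_0-1|+\lambda_0|v_\infty-v_0|\les\delta.
$$
\end{theorem}

Galilean boosts are unbounded on $\dot H^1$, so the case of large $\sigma$ does not follow from the case $\sigma=0$ by symmetry. We do not assert that $y(t)-2v_\infty t$ or $\theta(t)-|v_\infty|^2t$ converge.

The restriction $d\ge7$ is the condition for $W\in\dot H^{-1}$, and also for $xW\in L^2$. The proof says nothing about $d\le6$.

\subsection{Existence of trapped solutions}
The linearization at $W$ has one unstable mode, a Schwartz function $Y$ (see Lemma \ref{spec}). It is the only obstruction to \eqref{res}.

\begin{corollary}\label{exist}
Let $d\ge7$ and $v_0\in\R^d$. For every sufficiently small $g\in\dot H^1$ there exists $c\in\R$, with $|c|\les\|g\|_{\dot H^1}$, such that the solution with
$$
u(0)=e^{iv_0\cdot x}(W+cY)+g
$$
is global forward in time and satisfies \eqref{res}, with $|\lambda_\infty-1|+|v_\infty-v_0|\les\|g\|_{\dot H^1}$.
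\end{corollary}

The number $c$ is found by a connectedness argument, and we do not prove that it is unique.

\subsection{History of the problem}
Scattering below the ground state is due to Kenig--Merle \cite{KM} for radial data in dimensions $3$ to $5$, and to Killip--Visan \cite{KV} for general data in dimensions $d\ge5$. Radial solutions with $E(u)=E(W)$ were classified by Duyckaerts--Merle \cite{DM} and Li--Zhang \cite{LZ}. On the side $\|\nabla u\|_2<\|\nabla W\|_2$, Su--Zhao \cite{SZ} removed the symmetry assumption for $d\ge5$; see also \cite{MMMZ}.

Above the threshold, Nakanishi--Roy \cite{NR} showed that radial solutions in $\R^3$ with energy close to $E(W)$ scatter, blow up, or stay near the ground states. The behavior in the last case was left undetermined. In $\R^3$ it includes concentration and spreading in infinite time (Ortoleva--Perelman \cite{OP}) and finite time blow-up (Schmid \cite{Schm}, Kim \cite{K2}). In higher dimensions, solutions in which one of two bubbles concentrates were constructed by Jendrej \cite{J} for $d\ge7$ and by Jendrej--Li--Xu \cite{JLX} for $d=6$. The latter paper describes soliton resolution for \eqref{nls} as completely open. We have found no asymptotic stability theorem for $W$ in the literature.

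The closest result for another equation is that of Collot--Merle--Rapha\"el \cite{CMR}. They classified the flow near $W$ for the energy-critical heat equation, also for $d\ge7$ and without symmetry. Theorem \ref{main} is the Schr\"odinger counterpart of their exclusion of type II blow-up. Their setting has dissipation and no moving solitons. For the critical wave equation, Krieger--Nakanishi--Schlag \cite{KNS} constructed a center-stable manifold in the energy space, which contains type II blow-up solutions.

For the cubic equation in $\R^3$, whose solitons decay exponentially and whose neutral modes lie in a spectral gap, conditional asymptotic stability was proved by Schlag \cite{Schl} and, in the critical space, by Beceanu \cite{B2}.

We borrow three ingredients. Lemma \ref{kernel} adapts \cite[Lemma 3.1]{BS}, and the replacement of the point spectrum by a damping term also comes from \cite{B1,BS}. Correcting the scale by a pairing with a slowly decaying function is an idea of Gustafson--Nakanishi--Tsai \cite{GNT}, who used it for equivariant Schr\"odinger maps, where there is no translation. Finally, we rely on Kim's theorem \cite{K1} that the linearized operator has no nonzero embedded eigenvalues. This is why our results carry no spectral hypothesis.

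\subsection{An application}
Together with the known results at and below the threshold, Theorem \ref{main} yields a statement in which the solution is not assumed to be near a soliton.

\begin{theorem}[Soliton resolution near the threshold]\label{resol}
Let $d\ge7$. There exists $\varepsilon_0>0$ such that every solution of \eqref{nls} with
$$
E(u)<E(W)+\varepsilon_0,\qquad\limsup_{t\to T_+}\|\nabla u(t)\|_2^2<\|\nabla W\|_2^2+\varepsilon_0
$$
has $T_+=\infty$, and either scatters to a free wave in $\dot H^1$ or satisfies \eqref{res}.
\end{theorem}

\section{Notations and basic estimates}
\subsection{Notations}
Implicit constants depend only on $d$ and $\sigma$. We write
$$
\la g,h\ra=\re\int g\bar h,\qquad r=(1+|x|^2)^{1/2},\qquad\beta=\frac{d-2}2,\qquad\Lambda=\beta+x\cdot\nabla.
$$
Then $1<p<2$, $W\sim r^{2-d}$, $W^{p-1}\sim r^{-4}$, and $r^{5/4}W\in L^2$. Also $\lambda\partial_\lambda W_\lambda=-\Lambda W_\lambda$ and
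\begin{equation}\label{LW}
\la\Lambda W_\lambda,W_\lambda\ra=-\lambda^2\|W\|_2^2,\qquad\Lambda W=-\beta W+O(r^{-2}W).
\end{equation}

The linearized operators are real-linear:
$$
L\psi=-\Delta\psi-f'(W)\psi,\qquad f'(W)\psi=W^{p-1}(p\re\psi+i\im\psi),\qquad\cL=-iL.
$$
A subscript $\lambda$ on $L$ or $\cL$ means that $W$ is replaced by $W_\lambda$. The functions
$$
\phi_0=-iW,\qquad\phi_k=\partial_kW\quad(1\le k\le d),\qquad\phi_{d+1}=\Lambda W
$$
lie in the kernel of $\cL$, and $\phi_j^\lambda$ denotes the same expressions formed from $W_\lambda$. The adjoint $\cL^*\psi=L(i\psi)$ annihilates $W$, $i\Lambda W$ and $i\partial_kW$. Furthermore,
\begin{equation}\label{gen}
\begin{gathered}
\cL(ix_kW)=-2\partial_kW,\\
\la\phi_j,i\partial_kW\ra=0,\qquad\la ix_kW,i\partial_lW\ra=-\tfrac12\delta_{kl}\|W\|_2^2.
\end{gathered}
\end{equation}
Fix a nonzero radial $\chi_0\in C_c^\infty$, $\chi_0\ge0$, supported in the unit ball, where $\Lambda W>0$. Let $Z_0$, $Z_k$, $Z_{d+1}$ be the real multiples of $i\chi_0$, $x_k\chi_0$, $\chi_0$ for which
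$$
\la\phi_j,Z_l\ra=\delta_{jl}.
$$
Note that $\la ix_kW,Z_l\ra=0$ for all $k$ and $l$.

In spectral arguments we complexify. That is, we identify $\psi$ with $(\psi,\bar\psi)$ and then allow arbitrary pairs $(\psi^+,\psi^-)$. Real-linear operators and the functionals $\la\cdot,g\ra$ are extended complex-linearly. The spectral parameter $z$ is a scalar of the complexified space.

With $L^{q,2}$ denoting Lorentz spaces, we use the norms
\begin{gather*}
\|g\|_X=\|\nabla g\|_{L^{\frac{2d}{d-2},2}},\qquad\|g\|_{X'}=\|\nabla g\|_{L^{\frac{2d}{d+2},2}},\\
\|g\|_{H_+}=\|r^{5/4}g\|_{H^1},\qquad\|g\|_{H_-}=\|r^{-9/4}g\|_{H^1},\\
\|g\|_{\cS(I)}=\|g\|_{L^\infty(I;\dot H^1)}+\|g\|_{L^2(I;X)},\qquad\|g\|_{\mathcal Z(I)}=\|g\|_{L^{\frac{2(d+2)}{d-2}}(I\times\R^d)}.
\end{gather*}
By Sobolev embedding and interpolation, $\|g\|_{\mathcal Z(I)}\les\|g\|_{\cS(I)}$.

\subsection{Basic estimates}
The endpoint Strichartz estimate of Keel--Tao \cite{KT}, in its Lorentz form, states that a solution of $\partial_tg=i\Delta g+F$ on $I=[0,T]$ satisfies
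\begin{equation}\label{str}
\|g\|_{\cS(I)}\les\|g(0)\|_{\dot H^1}+\|F\|_{L^2(I;X')+L^1(I;\dot H^1)}.
\end{equation}
We use the following local theory for \eqref{nls}; see \cite{TV,KV}. Data in $\dot H^1$ have a unique maximal solution, whose $\cS$ norm is finite on compact intervals. If $\|u\|_{\mathcal Z([0,T_+))}<\infty$, then $T_+=\infty$ and $u$ scatters. On any interval where the $\mathcal Z$ norm is finite, the solution depends continuously on the data.

Write $N_\lambda(\psi)=f(W_\lambda+\psi)-f(W_\lambda)-f'(W_\lambda)\psi$ and $\vartheta=1/(d-2)$.

\begin{lemma}\label{basic}
Let $|v|\le\sigma+1$, $\frac12\le\lambda\le2$ and $\epsilon=S_\pi\psi\in\dot H^1$. Then
\begin{gather}
\|r^{-1}\psi\|_2\les\|\epsilon\|_{\dot H^1},\qquad\|r^{-2}\psi\|_2+\|\psi\|_{H_-}\les\|\epsilon\|_X,\label{emb}\\
\|S_\pi F\|_{X'}\les\|F\|_{H_+},\label{emb2}\\
\Big(\int W|\psi|\Big)^2\les\|r^{-1}\psi\|_2\|r^{-2}\psi\|_2,\qquad\int W|N_\lambda(\psi)|\les\|r^{-2}\psi\|_2^2.\label{pair}
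\end{gather}
If $\|\epsilon\|_{\dot H^1}\le1$, then also
\begin{equation}\label{nonlin}
\|S_\pi N_\lambda(\psi)\|_{X'}\les\|\epsilon\|_{\dot H^1}^\vartheta\|\epsilon\|_X.
\end{equation}
\end{lemma}
\begin{proof}
We may take $\theta=0$ and $y=0$. The bounds \eqref{emb} and \eqref{emb2} follow from Hardy's inequality, the Sobolev inequality $\|\epsilon\|_{L^{2d/(d-4),2}}\les\|\epsilon\|_X$, and H\"older's inequality with $r^{-1}\in L^{d,\infty}$ and $r^{-2}\in L^{d/2,\infty}$.

For $R\ge1$ we have $\|r^2W\|_{L^2(r\le R)}\les R^{1/2}$ and $\|rW\|_{L^2(r\ge R)}\les R^{-1/2}$, because $d\ge7$. Hence
$$
\int W|\psi|\les R^{1/2}\|r^{-2}\psi\|_2+R^{-1/2}\|r^{-1}\psi\|_2.
$$
Choosing $R=\|r^{-1}\psi\|_2/\|r^{-2}\psi\|_2$ gives the first bound in \eqref{pair}. The second follows from $|N_\lambda(\psi)|\les W^{p-2}|\psi|^2$, which holds for all $\psi$ since $p<2$.

Finally, $S_\pi N_\lambda(\psi)=f(Q+\epsilon)-f(Q)-f'(Q)\epsilon$ with $Q=Q_\pi$, and $|\nabla Q|\les W$. Treating $|\epsilon|\le|Q|/2$ and $|\epsilon|>|Q|/2$ separately, we get
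\begin{align*}
|\nabla S_\pi N_\lambda(\psi)|&\les|\epsilon|^{p-1}|\nabla\epsilon|+W^{p-1}|\epsilon|\min(|\epsilon|/W,1)\\
&\les|\epsilon|^{4\vartheta}|\nabla\epsilon|+r^{-3}|\epsilon|^{1+\vartheta}.
\end{align*}
For the first term use $|\epsilon|^{4\vartheta}\in L^{d/2}$. For the second use $r^{-3}\in L^{2d/5}$, $|\epsilon|^\vartheta\in L^{2d}$ and $\epsilon\in L^{2d/(d-4),2}$. This proves \eqref{nonlin}.
\end{proof}

The spectral information that we need is known.

\begin{lemma}\label{spec}
\emph{(i)} $L$ has exactly one negative eigenvalue, which is simple. The solutions of $L\psi=0$ in $\dot H^1$ are the real linear combinations of $\phi_0,\dots,\phi_{d+1}$.

\emph{(ii)} There are $\mu>0$ and a radial Schwartz function $Y\neq0$ with $\cL Y=\mu Y$.

\emph{(iii)} If $\re z\ge0$, $z\ne0$, and $\psi\ne0$ in the complexified space $H^2$ solves $\cL\psi=z\psi$, then $z=\mu$ and $\psi$ is a multiple of $Y$.
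\end{lemma}
\begin{proof}
For (i) and (ii) see \cite{Rey,DM,LZ}. For $z\in i\R\setminus\{0\}$, (iii) is the energy-critical case of Kim's theorem \cite{K1}.

The case $\re z>0$ is a standard consequence of (i). The operator $\cL$ is skew for the Hermitian form $(L\cdot,\cdot)$. So this form vanishes identically on the span $\mathcal E$ of the eigenfunctions whose eigenvalues have positive real part. If $\dim\mathcal E\ge2$, some nonzero $\zeta\in\mathcal E$ is orthogonal to the negative eigenfunction of $L$. Then $(L\zeta,\zeta)=0$ forces $L\zeta=0$, whereas $\cL$ is injective on $\mathcal E$.
\end{proof}

We have $\la Y,i\bar Y\ra=2\mu^{-1}\la L(i\im Y),i\im Y\ra>0$. Let $Y^*$ be the real multiple of $i\bar Y$ with $\la Y,Y^*\ra=1$. Then $\cL^*Y^*=\mu Y^*$, and
\begin{equation}\label{Yorth}
\la\phi_j,Y^*\ra=\la ix_kW,Y^*\ra=\la Y,i\partial_kW\ra=0.
\end{equation}

The next lemma concerns only the path. It constructs an approximate solution of $\partial_th+i(\dot v\cdot x)h=0$ that stays close to $1$ in a weighted sense.

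\begin{lemma}\label{cutoff}
Let $I$ be a compact interval, $0<\nu\le1$, and $v\in C^1(I;\R^d)$ with $\int_I|\dot v|\le\nu$. There is a function $h(t,x)$, Lipschitz in $t$, smooth and compactly supported in $x$, with $|h|\le1$ and
\begin{equation}\label{hk}
|h-1|+r|\nabla h|+r^2|\Delta h|+r^2\big|\partial_th+i(\dot v\cdot x)h\big|\les k(t,x),
\end{equation}
where $0\le k\les1$ and
\begin{equation}\label{kint}
\int_I\|Wk(t)\|_2^2\,dt\les\nu.
\end{equation}
The constants do not depend on $I$.
\end{lemma}
\begin{proof}
Extend $\dot v$ by zero outside $I$. Starting at the left endpoint of $I$, choose consecutive intervals $J_1,J_2,\dots$ such that
$$
|J_j|^{1/2}\int_{J_j}|\dot v|=1,
$$
until no variation is left. Each has length at least $1$, so there are finitely many. The last may extend beyond $I$. By construction $\sum_j|J_j|^{-1/2}\le\nu$.

Fix $\ell_0\ge1$ with $|I|\ell_0^{-3/2}\le\nu$, and set
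$$
\ell(t)=\min\Big(\ell_0,\ \min_j\big(|J_j|+\dist(t,J_j)\big)\Big).
$$
Then $\ell\ge1$, $\ell$ is $1$-Lipschitz, and
\begin{equation}\label{ell}
\int_I\ell^{-3/2}\,dt\le\nu+\sum_j\int_\R\big(|J_j|+\dist(t,J_j)\big)^{-3/2}dt\les\nu.
\end{equation}

Let $\omega(t,r)=\int_{t-r^2}^t|\dot v|$. Any $J_j$ that meets $[t-\ell(t)/2,t]$ has length at least $\ell(t)/2$. So there are at most three of them, and
\begin{equation}\label{om}
\omega(t,r)\les\ell(t)^{-1/2}\les r^{-1}\qquad\text{if }r^2\le\ell(t)/2.
\end{equation}

Take a smooth $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,\infty)$. Define
$$
g(t,x)=\int_{-\infty}^t\dot v(s)\,\chi\Big(\frac{t-s}{r^2}\Big)ds,\qquad h(t,x)=\chi\Big(\frac{r^2}{\ell(t)}\Big)e^{-ix\cdot g(t,x)}.
$$
Differentiating under the integral sign gives
$$
|g|+r|\nabla g|+r^2|\nabla^2g|+r^2|\partial_tg-\dot v|\les\omega(t,r).
$$
Together with \eqref{om} and $|\dot\ell|\le1$, this yields \eqref{hk} with the bounded function
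$$
k=r\omega(t,r)\,\mathbf 1_{r^2\le\ell(t)/2}+\mathbf 1_{r^2\ge\ell(t)/4}.
$$

Since $d\ge7$, we have $W^2r^{d-1}\les r^{-4}$. Hence, by \eqref{om},
$$
\|Wk(t)\|_2^2\les\ell(t)^{-3/2}+\ell(t)^{-1/2}\int_1^\infty\mathbf 1_{r^2\le\ell(t)/2}\,\frac1{r^2}\int_{t-r^2}^t|\dot v(s)|\,ds\,dr.
$$
The first term is handled by \eqref{ell}. In the second, $|t-s|\le\ell(t)/2$, so $\frac12\ell(t)\le\ell(s)\le\frac32\ell(t)$ and $r^2\le\ell(s)$. For fixed $s$ and $r$, the variable $t$ ranges over an interval of length $r^2$. Integrating first in $t$, we bound the contribution of this term to \eqref{kint} by
$$
C\int|\dot v(s)|\,\ell(s)^{-1/2}\int_1^{\ell(s)^{1/2}}dr\,ds\les\nu.\qedhere
$$
\end{proof}

\section{Proof of the main statements}
For a $C^1$ path $\pi(t)$, write $S(t)=S_{\pi(t)}$ and
\begin{gather*}
m_0=\dot\theta-v\cdot\dot y+|v|^2,\qquad m'=(m_1,\dots,m_d)=\dot y-2v,\\
m_{d+1}=\dot\lambda/\lambda,\qquad m=(m_0,m',m_{d+1}).
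\end{gather*}
Along an exact soliton, $m$ and $\dot v$ vanish. In general,
\begin{equation}\label{conj}
(\partial_t-i\Delta)S(t)\psi=S(t)\big(\partial_t-i\Delta+im_0+i\dot v\cdot x-m'\cdot\nabla\big)\psi.
\end{equation}

We begin with the dependence of the conjugated propagator on the path. Let
$$
\cT_\pi F(t)=\int_0^tS(t)^{-1}e^{i(t-s)\Delta}S(s)F(s)\,ds,\qquad\cT_0F(t)=\int_0^te^{i(t-s)\Delta}F(s)\,ds.
$$

\begin{lemma}\label{kernel}
For $\tau>0$ the operator $e^{i\tau\Delta}:H_+\to H_-$ is compact, depends on $\tau$ continuously in norm, and has norm $\les(1+\tau)^{-9/8}$.

For every $\eta>0$ there is $\delta_2>0$, independent of $T$, such that
$$
\|\cT_\pi-\cT_0\|_{L^2(0,T;H_+)\to L^2(0,T;H_-)}\le\eta
$$
whenever $|m_0|+|m'|+|v-v(0)|\le\delta_2$ on $[0,T]$.
\end{lemma}
\begin{proof}
For $\alpha\in\R$, $b\in\R^d$ and $|w|\le1$, let
$$
K(\tau;\alpha,b,w)F=e^{i\alpha}e^{iw\cdot x}(e^{i\tau\Delta}F)(x+b).
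$$
This operator is uniformly bounded on $H^1$. If $\frac12-\frac1q=\frac9{8d}$, it maps $W^{1,q'}$ to $W^{1,q}$ with norm $\les\tau^{-9/8}$. Since $r^{-5/4}\in L^{8d/9}$, we have $H_+\subset W^{1,q'}$ and $W^{1,q}\subset H_-$. Therefore
\begin{equation}\label{Kdecay}
\|K(\tau;\alpha,b,w)\|_{H_+\to H_-}\les(1+\tau)^{-9/8}
\end{equation}
uniformly in $(\alpha,b,w)$.

Let $\chi_R$ be a smooth cutoff to $|x|\les R$. The $H^1$ bound gives $\|K-\chi_RK\chi_R\|_{H_+\to H_-}\les R^{-5/4}$, again uniformly. The operator $\chi_RK\chi_R$ has a smooth compactly supported kernel, which depends smoothly on $\tau>0$ and on $(\alpha,b,w)$. So $K:H_+\to H_-$ is compact, and norm continuous in all its parameters.

By Galilean covariance,
$$
S(t)^{-1}e^{i(t-s)\Delta}S(s)=K\big(t-s;\alpha,b,v(s)-v(t)\big),
$$
where, with $v$, $m_0$, $m'$ evaluated at the integration variable,
\begin{align*}
\alpha&=-\int_s^t\big(m_0+(v-v(s))\cdot m'+|v-v(s)|^2\big),\\
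b&=\int_s^t\big(m'+2(v-v(s))\big).
\end{align*}
Thus $|\alpha|+|b|\le C\delta_2(t-s)$ if $\delta_2\le\frac12$. By Young's inequality, the norm of $\cT_\pi-\cT_0$ is at most
$$
\int_0^\infty\ \sup_{|\alpha|+|b|\le C\delta_2\tau,\ |w|\le2\delta_2}\big\|K(\tau;\alpha,b,w)-K(\tau;0,0,0)\big\|_{H_+\to H_-}\,d\tau.
$$
This tends to zero with $\delta_2$, by \eqref{Kdecay} and dominated convergence.
\end{proof}

Next we modify $\cL$ so that all its neutral and unstable modes are damped. Fix $\xi_k\in C_c^\infty$ with $\la\xi_k,i\partial_lW\ra=\delta_{kl}$, and define
\begin{equation}\label{V}
\begin{split}
\cV\psi=if'(W)\psi&-\sum_{j=0}^{d+1}\la\cL\psi+\psi,Z_j\ra\phi_j\\
&-\sum_{k=1}^d\la\psi,i\partial_kW\ra\xi_k-2\mu\la\psi,Y^*\ra Y.
\end{split}
\end{equation}
This operator is bounded from $H_-$ to $H_+$, because $W^{p-1}\sim r^{-4}$, $\phi_j\in H_+$ and $r^{9/4}\nabla W\in L^2$. For $\re z\ge0$ let
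$$
R_0(z)=\int_0^\infty e^{-z\tau}e^{i\tau\Delta}\,d\tau:H_+\to H_-,
$$
acting on the complexified spaces. For $\re z>0$ this is $(z-i\Delta)^{-1}$, and on the imaginary axis it is the boundary value of that resolvent.

\begin{lemma}\label{inj}
If $\re z\ge0$ and $\psi\in H_-$ satisfies $\psi=R_0(z)\cV\psi$, then $\psi=0$.
\end{lemma}
\begin{proof}
We have $z\psi=i\Delta\psi+\cV\psi$ in the sense of distributions. We test this equation against three families of functions, using \eqref{gen} and \eqref{Yorth}.

Testing against $i\partial_kW$ gives $(z+1)\la\psi,i\partial_kW\ra=0$. The integration by parts is justified by a cutoff, since $\psi\nabla W\in L^1$. Testing against $Y^*$ then gives $(z+\mu)\la\psi,Y^*\ra=0$. Testing against $Z_j$ then gives $(z+1)\la\psi,Z_j\ra=0$. All these pairings therefore vanish, and with $c_j=\la\cL\psi,Z_j\ra$ we get
\begin{equation}\label{red}
\psi=R_0(z)\Big(if'(W)\psi-\sum c_j\phi_j\Big),\qquad(\cL-z)\psi=\sum c_j\phi_j.
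\end{equation}
It suffices to show that $\psi$ is a combination of the $\phi_j$, because $\la\psi,Z_j\ra=0$ for all $j$.

\emph{Case $z\ne0$.} Put $\zeta=\psi+z^{-1}\sum c_j\phi_j$. Since $\phi_j\in H_+\cap H^2$ and $\cL\phi_j=0$, we have $\phi_j=R_0(z)(z\phi_j+if'(W)\phi_j)$. On the imaginary axis this follows by taking a limit from $\re z>0$. Hence
$$
\zeta=R_0(z)\big(if'(W)\zeta\big),\qquad\cL\zeta=z\zeta,\qquad\la\zeta,Y^*\ra=0.
$$
If $\zeta\in H^2$, then Lemma \ref{spec}(iii) gives $\zeta=0$, as required.

That $\zeta\in H^2$ is clear when $\re z>0$. Let $z=i\omega$, with $\omega>0$ for definiteness. Put
$$
\begin{pmatrix}g^+\\g^-\end{pmatrix}=\frac{W^{p-1}}2\begin{pmatrix}p+1&p-1\\p-1&p+1\end{pmatrix}\begin{pmatrix}\zeta^+\\\zeta^-\end{pmatrix}\in r^{-7/4}L^2.
$$
Then $\zeta^+=(-\Delta+\omega)^{-1}g^+\in H^2$, and $\zeta^-$ is a boundary value of the resolvent $(-\Delta-\omega)^{-1}$ applied to $g^-$. In particular $\zeta^-\in rL^2$, by the limiting absorption principle.

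The matrix above is real and symmetric, so $\int(\zeta^+\overline{g^+}+\zeta^-\overline{g^-})$ is real. The first summand has a real integral, hence so does the second. This forces $\widehat{g^-}=0$ on the sphere of radius $\sqrt\omega$. By Agmon's theorem \cite[Theorem 3.2]{Ag}, if $r^sg\in L^2$ with $s>\frac12$ and $\hat g$ vanishes on that sphere, then $r^{s-1}(-\Delta-\omega\mp i0)^{-1}g\in L^2$. With $s=\frac74$ we obtain $\zeta^-\in L^2$, and the equation gives $\zeta^-\in H^2$.

\emph{Case $z=0$.} Test the second equation in \eqref{red} against $W$ and $i\Lambda W$, cut off at radius $R$. The error caused by the cutoff is
$$
\les R^{-2}\int_{r\sim R}W|\psi|\les R^{9/4-d/2}\|\psi\|_{H_-},
$$
which tends to zero. By \eqref{LW}, it follows that $c_{d+1}=c_0=0$. By \eqref{gen}, the function $\zeta=\psi+\frac12\sum_{k=1}^dc_k(ix_kW)\in H_-$ then solves $L\zeta=0$.

Thus $\Delta\zeta\in r^{-7/4}L^2\subset L^{2d/(d+2)}$. There is no nonzero harmonic function in $r^{9/4}L^2$, so $\zeta\in\dot H^1$. By Lemma \ref{spec}(i), $\zeta$ is a combination of the $\phi_j$. Pairing $\zeta$ with $i\partial_kW$ and using \eqref{gen} gives $c_k=0$. Hence $\psi=\zeta$ is a combination of the $\phi_j$.
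\end{proof}

\begin{proposition}\label{linear}
There is $\delta_2>0$ such that, if $|m_0|+|m'|+|v-v(0)|\le\delta_2$ on $[0,T]$, then every $\psi\in L^2(0,T;H_-)$ satisfies
$$
\|\psi\|_{L^2(0,T;H_-)}\les\|\psi-\cT_\pi\cV\psi\|_{L^2(0,T;H_-)}.
$$
Neither $\delta_2$ nor the constant depends on $T$.
\end{proposition}
\begin{proof}
By Lemma \ref{kernel}, $R_0(z)\cV$ is the Laplace transform of an integrable function with values in the compact operators on $H_-$. So it is compact, norm continuous for $\re z\ge0$, analytic for $\re z>0$, and tends to zero as $|z|\to\infty$. By Lemma \ref{inj} and the Fredholm alternative, $(I-R_0(z)\cV)^{-1}$ exists and is uniformly bounded for $\re z\ge0$.

As $H_-$ is a Hilbert space, the Paley--Wiener theorem shows that $I-\cT_0\cV$ is invertible on $L^2(0,\infty;H_-)$. Given $\psi$ on $[0,T]$, apply the inverse to $\mathbf 1_{[0,T]}(I-\cT_0\cV)\psi$. The result agrees with $\psi$ on $[0,T]$, by uniqueness for Volterra equations with bounded kernel. This proves the estimate with $\cT_0$ in place of $\cT_\pi$. Lemma \ref{kernel} allows us to absorb the difference $(\cT_\pi-\cT_0)\cV\psi$.
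\end{proof}

We turn to the nonlinear equation, and first choose the parameters.

\begin{lemma}\label{modul}
Every $u$ sufficiently close to $\cM_{\sigma+1}$ has a decomposition
\begin{equation}\label{dec}
\begin{gathered}
u=S_\pi(W_\lambda+\psi)=Q_\pi+\epsilon,\\
\la\psi,Z_j(\cdot/\lambda)\ra=0\ \ (0\le j\le d+1),\qquad\la\psi,i\partial_kW_\lambda\ra=0\ \ (1\le k\le d),
\end{gathered}
\end{equation}
with $\|\epsilon\|_{\dot H^1}\les\dist(u,\cM_{\sigma+1})$. The parameters depend continuously on $u$, with $\theta$ taken modulo $2\pi$, and they are $C^1$ in time along a solution of \eqref{nls}.

If $u$ is close to $e^{iv_0\cdot x}W$, with $|v_0|\le\sigma+1$, then $|\pi-(0,0,v_0,1)|\les\|u-e^{iv_0\cdot x}W\|_{\dot H^1}$.
\end{lemma}
\begin{proof}
The conditions are covariant under scaling, translation and phase rotation. So we may work near $e^{iv_0\cdot x}W$, with $v_0$ in a compact set.

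With $\psi=S_\pi^{-1}u-W_\lambda$, the pairings in \eqref{dec} are $C^1$ functions of $(u,\pi)$, because $x\nabla W\in L^{2d/(d+2)}$. The map $\pi\mapsto Q_\pi\in\dot H^1$ is $C^1$, because $xW\in L^2$. At the base point, the derivatives of $\psi$ in $\theta$, $y_k$, $\lambda$ and $v_k$ are
$$
\phi_0,\qquad\phi_k-(v_0)_k\phi_0,\qquad\phi_{d+1},\qquad-ix_kW.
$$
The Jacobian is therefore invertible, by \eqref{gen} and the choice of the $Z_j$. The implicit function theorem gives the decomposition and the bounds.

A sequence in $\cM_{\sigma+1}$ whose scales or centers leave every compact set tends weakly to zero. Hence solitons that are close in $\dot H^1$ have close parameters, after one of them is normalized, and the local decompositions agree. Finally, a solution of \eqref{nls} has $\partial_tu\in C_t\dot H^{-1}$, and the test functions lie in $H^1$. So the pairings are $C^1$ in $(t,\pi)$, and $\pi(t)$ is $C^1$.
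\end{proof}

By \eqref{conj} and $\Delta W_\lambda+f(W_\lambda)=0$, a solution decomposed as in \eqref{dec} satisfies
\begin{equation}\label{psi}
\begin{split}
\partial_t\psi=\cL_\lambda\psi&+iN_\lambda(\psi)+\sum_jm_j\phi_j^\lambda-i(\dot v\cdot x)W_\lambda\\
&+(m'\cdot\nabla-im_0-i\dot v\cdot x)\psi.
\end{split}
\end{equation}
Equivalently,
\begin{equation}\label{eps}
\partial_t\epsilon=i\Delta\epsilon+S(t)\Big(if'(W_\lambda)\psi+\sum_jm_j\phi_j^\lambda+iN_\lambda(\psi)-i(\dot v\cdot x)W_\lambda\Big).
\end{equation}

In the next three statements we assume that, for some $|v_0|\le\sigma$ and a small constant $\delta_1$,
\begin{equation}\label{H}
|\lambda-1|+|v-v_0|+\|\epsilon\|_{\dot H^1}\le\delta_1\qquad\text{on }[0,T].
\end{equation}
The implicit constants are independent of $T$ and of $\delta_1$, once $\delta_1$ is small. We set
$$
n(t)=\|r^{-2}\psi(t)\|_2,\qquad a(t)=\la\psi(t),Y^*\ra.
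$$
By Lemma \ref{basic}, $|a|\les n\les\min(\|\epsilon\|_{\dot H^1},\|\epsilon\|_X)$.

\begin{lemma}\label{odes}
Under \eqref{H},
$$
|m|\les n,\qquad|\dot v|\les n^2,\qquad\big|m_j+\la\cL\psi,Z_j\ra\big|+|\dot a-\mu a|\les\delta_1n.
$$
\end{lemma}
\begin{proof}
Differentiate $\la\psi,i\partial_kW_\lambda\ra=0$ and insert \eqref{psi}. The terms $\cL_\lambda\psi$ and $m_j\phi_j^\lambda$ drop out, and $-i(\dot v\cdot x)W_\lambda$ contributes $\frac12\dot v_k\|W_\lambda\|_2^2$. Since $rW\in L^2$, the bounds \eqref{pair} give
$$
|\dot v|\les n^2+|m|\int r^{-1}W|\psi|+|\dot v|\int W|\psi|\les n^2+|m|n+\delta_1|\dot v|.
$$
Differentiating $\la\psi,Z_j(\cdot/\lambda)\ra=0$ gives
$$
\big|m_j+\la\cL\psi,Z_j\ra\big|\les\delta_1(n+|m|+|\dot v|).
$$
Since $|\la\cL\psi,Z_j\ra|\les n$, these inequalities imply the bounds on $m$ and $\dot v$. For $\dot a$, pair \eqref{psi} with the Schwartz function $Y^*$, and use \eqref{Yorth} and $|\lambda-1|\le\delta_1$.
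\end{proof}

\begin{proposition}\label{strich}
Under \eqref{H}, $\|\epsilon\|_{\cS([0,T])}\les\|\epsilon(0)\|_{\dot H^1}+|a(T)|$.
\end{proposition}
\begin{proof}
Let $\cN=\cN(T)$ denote the left side, which is finite by the local theory. All time norms below are over $[0,T]$.

By \eqref{dec}, the pairings $\la\psi,Z_j\ra$ and $\la\psi,i\partial_kW\ra$ are $O(\delta_1n)$. Comparing with \eqref{V} and using Lemma \ref{odes}, we find
$$
if'(W_\lambda)\psi+\sum_jm_j\phi_j^\lambda=\cV\psi+2\mu aY+F,\qquad\|F\|_{H_+}\les\delta_1\|\epsilon\|_X.
$$
Let $\tilde\epsilon$ solve
$$
\partial_t\tilde\epsilon=i\Delta\tilde\epsilon+S(t)\big(2\mu aY+F+iN_\lambda(\psi)-i(\dot v\cdot x)W_\lambda\big),\qquad\tilde\epsilon(0)=\epsilon(0).
$$
We estimate the first three source terms in $L^2X'$, by Lemma \ref{basic}. We estimate the last in $L^1\dot H^1$, using $xW\in L^2$ and $\|\dot v\|_{L^1}\les\cN^2$. Integrating the equation for $a$ backward from $T$ gives
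$$
\|a\|_{L^2}\les|a(T)|+\delta_1\cN.
$$
So \eqref{str} yields
$$
\|\tilde\epsilon\|_\cS\les\|\epsilon(0)\|_{\dot H^1}+|a(T)|+\delta_1^\vartheta\cN+\cN^2.
$$

By \eqref{eps} and Duhamel's formula, $\psi-\cT_\pi\cV\psi=S(t)^{-1}\tilde\epsilon$. Proposition \ref{linear} applies, because $|m|+|v-v(0)|\les\delta_1$. With \eqref{emb}, it gives $\|\psi\|_{L^2H_-}\les\|\tilde\epsilon\|_\cS$. Applying \eqref{str} and \eqref{emb2} to $\epsilon-\tilde\epsilon$, we get
$$
\cN\les\|\tilde\epsilon\|_\cS+\|\cV\psi\|_{L^2H_+}\les\|\epsilon(0)\|_{\dot H^1}+|a(T)|+\delta_1^\vartheta\cN+\cN^2.
$$
The same inequality holds with $T$ replaced by any smaller time. The first two terms on the right are always $O(\delta_1)$, the function $\cN$ is continuous, and $\cN(0)\le\delta_1$. Hence $\cN(T)\les\delta_1$, and the last two terms can be absorbed.
\end{proof}

It remains to control the scale, for which Lemma \ref{odes} gives only $\dot\lambda\in L^2_t$.

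\begin{proposition}\label{scale}
Under \eqref{H}, for $0\le t_0\le t_1\le T$,
$$
\Big|\log\frac{\lambda(t_1)}{\lambda(t_0)}\Big|\les\sum_{j=0,1}\big(\|\epsilon(t_j)\|_{\dot H^1}\,n(t_j)\big)^{1/2}+\int_{t_0}^{t_1}n^2\,dt.
$$
\end{proposition}
\begin{proof}
If $\int_{t_0}^{t_1}n^2=0$, then $\lambda$ is constant on $[t_0,t_1]$. Otherwise, apply Lemma \ref{cutoff} on $[t_0,t_1]$ with $\nu=C\int_{t_0}^{t_1}n^2$. This is allowed by Lemma \ref{odes}, and $\nu\le1$ by Proposition \ref{strich}. Put
$$
q=\int W|\psi|,\qquad\varrho=n^2+n\|Wk\|_2.
$$
By \eqref{pair} and \eqref{kint},
\begin{equation}\label{qrho}
q^2\les\|\epsilon\|_{\dot H^1}\,n,\qquad\int_{t_0}^{t_1}\varrho\,dt\les\int_{t_0}^{t_1}n^2\,dt.
\end{equation}

Let $G$ be either $W_\lambda$ or $i\Lambda W_\lambda$, so that $\cL_\lambda^*G=0$. We differentiate $\la\psi,hG\ra$ using \eqref{psi}, and consider the terms in turn.

The terms $\cL_\lambda\psi$ and $-i(\dot v\cdot x)\psi$, together with the derivative of $h$, give
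$$
\big\la\psi,\ \cL_\lambda^*\big((h-1)G\big)+\big(\partial_th+i(\dot v\cdot x)h\big)G\big\ra.
$$
By \eqref{hk}, the second entry is $O(r^{-2}Wk)$. So this expression is $O(\varrho)$.

The nonlinear term is $O(n^2)$ by \eqref{pair}. The term $(\dot v\cdot x)W_\lambda$ contributes $O(|\dot v|)=O(n^2)$. Since $|\nabla(hG)|\les r^{-1}W$ and $rW\in L^2$, the term $m'\cdot\nabla\psi$ contributes $O(|m|n)=O(n^2)$.

In $\la m_j\phi_j^\lambda,hG\ra$ we may replace $h$ by $1$, at the cost of $O(|m|\,\|Wk\|_2)=O(\varrho)$.

What remains is
\begin{equation}\label{dG}
\frac d{dt}\la\psi,hG\ra=\sum_jm_j\la\phi_j^\lambda,G\ra+m_0\la\psi,ihG\ra+\la\psi,h\,\partial_tG\ra+O(\varrho).
\end{equation}

Define
$$
A=\frac{\la\psi,hW_\lambda\ra}{\lambda^2\|W\|_2^2},\qquad B=\frac{\la\psi,ih\Lambda W_\lambda\ra}{\lambda^2\|W\|_2^2},
$$
so that $|A|+|B|\les q$. We have $\partial_tW_\lambda=-m_{d+1}\Lambda W_\lambda$ and $\int r^{-2}W|\psi|\les n$. Hence \eqref{dG} and \eqref{LW} give
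\begin{align*}
\dot A&=-m_{d+1}+(\beta-2)m_{d+1}A-\beta^{-1}m_0B+O(\varrho),\\
\dot B&=m_0+O(nq)+O(\varrho).
\end{align*}
For $d=7,8$ we do not know that the products $m_{d+1}A$ and $m_0B$ are integrable. To leading order, however, they are exact derivatives:
$$
A\dot A=-m_{d+1}A+O(nq^2+\varrho),\qquad B\dot B=m_0B+O(nq^2+\varrho).
$$
By \eqref{qrho}, $nq^2\les n^2$. Therefore
$$
\frac d{dt}\Big(\log\lambda+A+\frac{\beta-2}2A^2+\frac1{2\beta}B^2\Big)=O(\varrho).
$$
Integrating over $[t_0,t_1]$ and using \eqref{qrho} completes the proof.
\end{proof}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{main}]
Fix $\delta_1$ as above, and let $\delta_0$ be much smaller. After rescaling, translating and rotating the phase, we have $\|u(0)-e^{iv_0\cdot x}W\|_{\dot H^1}\le\delta$ with $|v_0|\le\sigma$. Lemma \ref{modul} decomposes $u$ on all of $[0,T_+)$, with $\|\epsilon(t)\|_{\dot H^1}\les\delta$ and $|\lambda(0)-1|+|v(0)-v_0|\les\delta$.

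Suppose that \eqref{H} holds on $[0,T]$. Proposition \ref{strich}, Lemma \ref{odes} and Proposition \ref{scale} give
$$
\|\epsilon\|_{\cS([0,T])}\les\delta,\qquad\int_0^T|\dot v|\les\delta^2,\qquad\sup_{[0,T]}|\lambda-1|\les\delta.
$$
These bounds improve \eqref{H}. By continuity, they hold for all $T<T_+$. If $T_+$ were finite, both $Q_\pi$ and $\epsilon$ would have finite $\mathcal Z([0,T_+))$ norm, contrary to the local theory. So $T_+=\infty$.

The source term in \eqref{eps} has norm $O(\delta)$ in $L^2(0,\infty;X')+L^1(0,\infty;\dot H^1)$. By \eqref{str}, $e^{-it\Delta}\epsilon(t)$ converges in $\dot H^1$ to some $u_+$ with $\|u_+\|_{\dot H^1}\les\delta$. Free waves in $\dot H^1$ tend to zero in $L^{2d/(d-2)}$, and $r^{-2}\in L^d$. Hence $n(t)\to0$.

Since $\dot v\in L^1$, the velocity has a limit $v_\infty$. Since $n\to0$ and $n\in L^2$, Proposition \ref{scale} shows that $\log\lambda$ is Cauchy as $t\to\infty$. So $\lambda\to\lambda_\infty>0$. It follows that
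$$
e^{iv(t)\cdot x}W_{\lambda(t)}\to e^{iv_\infty\cdot x}W_{\lambda_\infty}\quad\text{in }\dot H^1,
$$
which gives the first line of \eqref{res}. The second line follows from $\dot y=2v+m'$, $\dot\theta=|v|^2+v\cdot m'+m_0$ and $|m|\les n\to0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{exist}]
Take $\sigma=|v_0|$ and $\delta=\|g\|_{\dot H^1}$, which we may assume to be positive. By Lemma \ref{modul} and \eqref{Yorth}, the solution with parameter $c$ has
$$
a(0)=c+O(\delta+c^2).
$$
Fix $M$ large, and consider $|c|\le2M\delta$. For small $\delta$, we have $\pm a(0)>M\delta$ when $c=\pm2M\delta$.

As long as $|a|\le M\delta$, Propositions \ref{strich} and \ref{scale} and Lemma \ref{odes} give
\begin{equation}\label{trap}
\|\epsilon\|_\cS+|\lambda-1|+|v-v_0|\les M\delta.
\end{equation}
So \eqref{H} persists and the solution can be continued. At a first time when $|a|=M\delta$, we have $|\dot a-\mu a|\les\delta_1M\delta$. If $\delta_1$ was chosen small enough, $|a|$ has a positive derivative at that time.

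Let $I_\pm$ be the set of $c\in[-2M\delta,2M\delta]$ for which $|a|\ge M\delta$ at some time, and $a$ has sign $\pm$ at the first such time. These two sets are disjoint and nonempty. They are relatively open, by the transversality just shown and continuous dependence on the data. So some $c$ belongs to neither. For this $c$, \eqref{trap} holds on all of $[0,T_+)$, and Theorem \ref{main} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{resol}]
We use two known results on solutions with $\|\nabla u(0)\|_2<\|\nabla W\|_2$. If $E(u)<E(W)$, then $u$ is global and $\|u\|_{\mathcal Z(\R)}<\infty$, by \cite{KV}. If $E(u)=E(W)$, then $u$ is global and its $\mathcal Z$ norm is finite on at least one of the two half-lines, by \cite{SZ} and \cite{LZ}.

A solution with $\|u\|_{\mathcal Z([0,T_+))}<\infty$ is global and scatters. Let $\delta_0$ be the constant of Theorem \ref{main} for $\sigma=0$. It suffices to show that, for small $\varepsilon_0$, every other solution satisfying the hypotheses has $\dist(u(t),\cM_0)<\delta_0$ for all $t$ near $T_+$.

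Suppose not. Then there are solutions $u_l$ and times $t_l$ such that $g_l=u_l(t_l)$ satisfies
$$
E(g_l)\le E(W)+\tfrac1l,\qquad\|\nabla g_l\|_2^2\le\|\nabla W\|_2^2+\tfrac1l,\qquad\dist(g_l,\cM_0)\ge\delta_0,
$$
and the $\mathcal Z$ norms of $u_l$ before and after $t_l$ are both at least $l$.

If $\|\nabla g_l\|_2\to\|\nabla W\|_2$ along a subsequence, the energy bound makes $g_l$ an extremizing sequence for the Sobolev inequality. Then $\dist(g_l,\cM_0)\to0$ by \cite{Li}, a contradiction. So $\limsup\|\nabla g_l\|_2<\|\nabla W\|_2$.

We now apply the profile decomposition, following the argument of \cite{KM} in the form given in \cite[Sections 2 and 3]{KV}. Along a subsequence, $g_l$ is a sum of rescaled and translated profiles $e^{is_l^j\Delta}\varphi^j$ and a remainder, and both $\|\nabla\cdot\|_2^2$ and $E$ decouple. For large $l$, each piece has gradient norm below $\|\nabla W\|_2$. By the Sobolev inequality it therefore satisfies $E\ge\frac1d\|\nabla\cdot\|_2^2$.

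If every nonlinear profile has energy below $E(W)$, then each has finite $\mathcal Z(\R)$ norm. The stability theory then bounds $\|u_l\|_{\mathcal Z(\R)}$ uniformly, a contradiction.

Otherwise there is a single profile, of energy $E(W)$, and the remainder tends to zero in $\dot H^1$. If $|s_l^1|\to\infty$, the free evolution of $g_l$ has vanishing $\mathcal Z$ norm on one half-line, so $u_l$ is small in $\mathcal Z$ on one side of $t_l$. If $s_l^1$ is bounded, then, up to symmetries, a subsequence of $g_l$ converges to some $g$ with $E(g)=E(W)$ and $\|\nabla g\|_2<\|\nabla W\|_2$. The solution with data $g$ has finite $\mathcal Z$ norm on one half-line. By stability, $u_l$ is uniformly bounded in $\mathcal Z$ on that side of $t_l$. Both cases contradict the choice of $u_l$.
\end{proof}

\end{document}
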